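\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\reg}{{\mathrm{reg}}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title[Compactifications of $\C^3$ with $b_2=1$]{On compactifications of
$\C^3$ with second Betti number one: Non-Moishezon examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact complex threefolds of algebraic dimension one which
contain $\C^3$ as the complement of an irreducible hypersurface. Thus
Hirzebruch's problem on compactifications of $\C^n$ with $b_2=1$ has
solutions which are not bimeromorphic to any K\"ahler manifold.
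\end{abstract}
\maketitle

\section{Introduction}

A \emph{compactification} of $\C^n$ is a connected compact complex manifold
$X$ with an analytic subset $A$ such that $X\setminus A\simeq\C^n$. The
number of irreducible components of $A$ equals $b_2(X)$. In 1954 Hirzebruch
\cite{Hi} asked for all compactifications with $b_2(X)=1$. For $n=2$ there
is only $\P^2$, by Remmert and Van de Ven \cite{RV}. Kodaira \cite{Ko}
proved that all compactifications of $\C^2$ are rational.

For $n=3$ the projective solutions were determined by Furushima, Mukai,
Nakayama, Peternell, Prokhorov and Schneider, see \cite{Fu1,PS2}. They are
$\P^3$, the quadric $Q^3$, the del Pezzo threefold $V_5$ and certain Fano
threefolds $V_{22}$. Projectivity is automatic if $A$ is normal \cite{PS1}.
There are also non-projective solutions which are Moishezon, i.e.\ which
have three algebraically independent meromorphic functions \cite{Fu2}. In
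arbitrary dimension, Li and Zhou \cite{LZ} showed that $X=\P^n$ if $A$ is
smooth and K\"ahler. To our knowledge every known solution of Hirzebruch's
problem is Moishezon.

The wider question is how much of the algebraic picture survives when a
complex Lie group, or a quotient by a discrete subgroup, is compactified
without a K\"ahler assumption. Winkelmann \cite{W1,W2} studied this for
compactifications with trivial logarithmic tangent bundle. These remain very
structured: they fiber over compact parallelizable manifolds, with
compactified commutative groups as fibers. For the groups $(\C^*)^n$, many
non-algebraic compactifications are known \cite{HV,LM}.

Here we treat the group $\C^3$ with the smallest possible boundary, and we
show that Hirzebruch's problem leads out of algebraic geometry. We start with
a weighted homogeneous polynomial $f$ on $\C^3$ whose zero set is the cone
over an elliptic curve. This cone can be closed up at infinity by a nodal
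rational curve, which yields a non-K\"ahler surface. First we extend this to
a partial compactification $X^\circ$ of $\C^3$ by one divisor. Then we study
the quotient of the remaining end of $X^\circ$ by $\C^*$. It turns out to be
a weighted blow-up of $\P(1,2,3)$. For this reason the end can be closed
smoothly by a single rational curve, and no second divisor is needed.

Several ingredients come from earlier work. The non-K\"ahler surface is due
to Inoue \cite{In}, and its toric description to Oda \cite{Od}. Enoki
\cite{En} compactified affine bundles over elliptic curves by cycles of
rational curves, and Looijenga \cite{Lo} deformed singular Inoue surfaces to
rational surfaces. A biholomorphism between an affine del Pezzo surface and
the complement of an anticanonical cycle appears in the theory of
$q$-Painlev\'e equations \cite{JR}. The Newlander--Nirenberg theorem has
been used to attach divisors at infinity in \cite{HHN,Li}. The chart which
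closes the end is an elementary birational cobordism in the sense of
\cite{Wl}.

\section{The main results}

\begin{theorem}\label{thm1}
There exists a compactification of $\C^3$ with $b_2=1$ which is not
Moishezon, and not even bimeromorphic to a K\"ahler manifold.
\end{theorem}

The examples depend on a complex number $q$ with $0<|q|<1$. Choose a
Weierstrass equation for the elliptic curve $E_q=\C^*/q^{\Z}$ and write it
in weighted homogeneous form:
\[
f=z_3^2-z_2^3-\alpha z_1^4z_2-\beta z_1^6 .
\]
Let $\C^*$ act on $\C^3$ by
$\lambda\cdot z=(\lambda z_1,\lambda^2z_2,\lambda^3z_3)$.

\begin{theorem}\label{thm2}
For every such $q$ there is a compactification $(X_q,A)$ of $\C^3$ with the
following properties.
\begin{enumerate}
\item The hypersurface $A$ is irreducible. The manifold $X_q$ is simply
connected, $H^2(X_q,\Z)=\Z[A]$ and $b_3(X_q)=0$. Furthermore
$K_{X_q}=-2A$ and $A^3=0$.
\item The action of $\C^*$ extends to $X_q$. It has four fixed points, with
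weights
\[
(1,2,3),\quad(-1,1,6),\quad(1,-1,-6),\quad(-1,-2,-3).
\]
\item The closure of $\{f=0\}$ is a compact surface whose desingularization
has first Betti number one. Hence $X_q$ is not bimeromorphic to a K\"ahler
manifold.
\item The field of meromorphic functions on $X_q$ is $\C(f)$.
\item If $X_q\simeq X_{q'}$, then $E_q\simeq E_{q'}$.
\end{enumerate}
\end{theorem}

In particular there are uncountably many pairwise non-isomorphic examples.
They have the rational cohomology ring of $S^2\times S^4$, so they are not
homotopy equivalent to any compact K\"ahler manifold.

\begin{remark}
The weights
\[
(1,2,3),\quad(-1,1,k),\quad(1,-1,-k),\quad(-1,-2,-3)
\]
form one of the families in the classification of almost complex circle
actions with four fixed points \cite{Ah,Ja}. They give $c_1^3=72-2k^2$. For
$k=2,3,4,5$ they are realized by $\P^3$, $Q^3$, $V_5$ and the
Mukai--Umemura threefold $V_{22}$ (see \cite{MU,KP}). Thus $X_q$ continues
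the list of projective solutions of Hirzebruch's problem by the term $k=6$.
\end{remark}

\begin{remark}
Our hypersurface $A$ is not normal. Hence the theorem says nothing about the
conjecture that a smooth boundary forces $X=\P^n$ (see \cite{BM,LZ}). We
also leave open whether a compactification of $\C^3$ with $b_2=1$ can have
algebraic dimension zero, and whether there are similar examples with
$b_2=1$ in higher dimensions.
\end{remark}

Throughout, a function $u$ has \emph{weight} $k$ if
$u(\lambda\cdot p)=\lambda^ku(p)$, and $\mu_k\subset\C^*$ is the group of
$k$-th roots of unity.

\section{The local model}

Let $T$ be the smooth toric surface whose fan consists of the cones spanned
by $(1,k)$ and $(1,k+1)$, $k\in\Z$, and their faces. It contains $(\C^*)^2$,
with coordinates $(x,w)$. It is covered by charts $U_k\simeq\C^2$ with
coordinates
\[
a_k=x^{-k}w,\qquad b_k=x^{k+1}w^{-1}.
\]
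The function $x=a_kb_k$ is holomorphic on $T$. Its zero set is the
complement of $(\C^*)^2$, and is an infinite chain of rational curves. The
map
\[
\gamma(x,w)=(qx,\,x^{-1}w)
\]
extends to an automorphism of $T$. It sends $U_k$ to $U_{k-1}$ and shifts
the chain by one step. On $(\C^*)^2$ we put
\[
h=-\log|q|,\qquad \ell=-\log|x|,\qquad
\rho=|w|\exp\Big(-\frac{\ell(\ell-h)}{2h}\Big).
\]

\begin{lemma}\label{lem-T}
\begin{enumerate}
\item The function $\rho$ is $\gamma$-invariant. On every bounded subset of
$U_k$ we have $\rho=O(|x|^N)$ for all $N$.
\item For each $c\in\C^*$ the map $(x,w)\mapsto(qx,cx^{-1}w)$ generates a
free and properly discontinuous action of $\Z$ on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\gamma$ replaces $\ell$ by $\ell+h$ and $\log|w|$ by
$\log|w|+\ell$. This gives the invariance. On a bounded subset of $U_k$ we
have
\begin{equation}\label{eq-w}
\mathrm{const}\cdot|x|^{k+1}\le|w|\le\mathrm{const}\cdot|x|^k ,
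\end{equation}
and the estimate for $\rho$ follows.

For (2) we may rescale $x$ and assume $c=1$. Let $O\subset T$ be open and
relatively compact. By \eqref{eq-w} there is $N>0$ such that $\ell\ge-N$ and
$|\log|w||\le N(1+|\ell|)$ on $O\cap(\C^*)^2$. If $\gamma^mO$ meets $O$ with
$m>0$, then there is $p\in O\cap(\C^*)^2$ with $\gamma^mp\in O$. Comparing
$\log|w|$ at these two points, we get
\[
m\ell+\tfrac12m(m-1)h\le N(2+2|\ell|+mh),\qquad \ell=\ell(p).
\]
Since $\ell\ge-N$, this bounds $m$ independently of $p$. So the action is
properly discontinuous. It is free because $\Z$ has no torsion.
\end{proof}

Let $\tau$ be the coordinate on a further factor $\C$. We let $\gamma$ and
$\lambda\in\C^*$ act on $T\times\C$ by
\[
\gamma(x,w,\tau)=(qx,x^{-1}w,q\tau),\qquad
\lambda\cdot(x,w,\tau)=(x,\lambda^{-1}w,\lambda^6\tau).
\]
These actions commute. Our local model is the threefold
\[
W=(T\times\C)/\langle\gamma\rangle .
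\]
It contains the irreducible hypersurface $A^\circ=\{x=0\}$, which has normal
crossings, and the nodal rational curve $C_0=\{x=\tau=0\}$. The function
$t=\tau/x$ descends to $W$, has weight $6$, and identifies
\[
W\setminus A^\circ=\big((\C^*)^2/\langle\gamma\rangle\big)\times\C .
\]
By Lemma~\ref{lem-T} the functions $\rho$ and
\[
\eta=|t|\rho^6
\]
extend to continuous functions on $W$ which vanish on $A^\circ$. The
function $\eta$ is $\C^*$-invariant, while
$\rho(\lambda\cdot p)=\rho(p)/|\lambda|$.

The next lemma will give all the compactness and separation statements we
need. It concerns two compact subsets of $U_0\times\C$:
\[
\Delta=\{|a_0|\le1,\ |b_0|\le1,\ |\tau|\le1\},\qquad
\Delta_1=\Delta\cap\{\tau=1\}.
\]

\begin{lemma}\label{lem-cover}
Let $p\in T\times\C$ be a point with $x\ne0$ and $\eta\le1$.
\begin{enumerate}
\item If $\rho(p)\le1$, then some $\gamma^mp$ lies in $\Delta$ or in
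$\lambda\cdot\Delta_1$ with $|\lambda|\ge1$.
\item If $\tau(p)\neq0$, then some $\gamma^mp$ lies in $\C^*\cdot\Delta_1$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(3)] The closure in $W$ of the image of
$\bigcup_{|\lambda|\ge1}\lambda\cdot\Delta_1$ does not meet $\{\tau=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\{x\ne0\}$ put $\theta=|w|\max(1,|\tau|^{1/6})$. Then
\begin{equation}\label{eq-theta}
|q|^{1/6}\,\theta/|x|\ \le\ \theta\circ\gamma\ \le\ \theta/|x| .
\end{equation}

(1) Applying a power of $\gamma$, we may assume $0\le\ell<h$. Then
$|w|\le\rho\le1$ and $|w|^6|\tau|\le\eta\le1$, so $\theta(p)\le1$. By
\eqref{eq-theta}, $\theta(\gamma^mp)\to\infty$ as $m\to+\infty$. Replace $p$
by $\gamma^mp$, where $m\ge0$ is minimal with $\theta(\gamma^{m+1}p)>1$.
Then $|x|<\theta\le1$ at $p$. Recall that $a_0=w$ and $b_0=x/w$. If
$|\tau|\le1$, it follows that $p\in\Delta$. Otherwise choose $\lambda$ with
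$\lambda^6=\tau$. Then $\lambda^{-1}\cdot p=(x,\lambda w,1)$ and
$|\lambda w|=\theta$, so $\lambda^{-1}\cdot p\in\Delta_1$.

(2) Use the same argument with $|w||\tau|^{1/6}$ in place of $\theta$.

(3) Points with $x\neq0$ are dense in $\Delta_1$. So if the claim fails,
there are points $p_j=(x_j,w_j,\tau_j)$ with
\[
0<|x_j|\le\theta(p_j)\le1,\qquad|\tau_j|\ge1,
\]
and integers $m_j$ such that $\gamma^{m_j}p_j$ converges to a point of some
$U_k\times\{0\}$. Since $q^{m_j}\tau_j\to0$, we have $m_j\to+\infty$. Write
$m=m_j$. For large $j$, \eqref{eq-theta} and \eqref{eq-w} give
\[
|x_j|^{1-m}\,|q|^{m/6-m(m-1)/2}\ \le\ \theta(\gamma^mp_j)
\ \le\ \mathrm{const}\cdot|q^mx_j|^{-|k|}.
\]
As $|x_j|\le1$, this is impossible for large $m$.
\end{proof}

\section{The boundary divisor}

Let $H=\P(1,2,3)=(\C^3\setminus\{0\})/\C^*$. It has two singular points, of
types $A_1$ and $A_2$, which are the images of the $z_2$-axis and the
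$z_3$-axis. The curve $E=\{f=0\}\subset H$ avoids them and is isomorphic to
$E_q$. The line bundle $L=\O_H(1)|_E$ has degree one, because $z_1$ has one
simple zero on $E$. Put
\[
S^\times=\{f=0\}\setminus\{0\},\qquad
\|z\|=(|z_1|^{12}+|z_2|^6+|z_3|^4)^{1/12}.
\]
Then $S^\times$ is the complement of the zero section in $L^{-1}$.

The line bundle $(\C^*\times\C)/\langle\gamma\rangle$ on $E_q$ has degree
one; a holomorphic section is the theta series
$\sum_nq^{n(n-1)/2}x^n$. Any two line bundles of degree one differ by a
translation. Using the inversion from $L^{-1}$ to $L$, we can therefore
identify
\[
S^\times=(\C^*)^2/\langle\gamma\rangle,\qquad
W\setminus A^\circ=S^\times\times\C ,
\]
compatibly with the actions of $\C^*$. The end of $S^\times$ at infinity in
$\C^3$ corresponds to $\rho\to0$. The quotient $(S^\times\times\C)/\C^*$ is
a line bundle over $E$, and $\eta$ is a norm on it.

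\begin{lemma}\label{lem-tube}
There are $0<\epsilon\le\frac12$ and a $\C^*$-equivariant diffeomorphism
$\phi$ from $\{\eta<2\epsilon\}\subset S^\times\times\C$ onto an open subset
of $\C^3\setminus\{0\}$ such that
\[
\phi(s,0)=s,\qquad f(\phi(s,t))=t,
\]
and $d\phi$ is complex linear along $\{t=0\}$.
\end{lemma}

\begin{proof}
The function $f$ has no critical point on $\C^3\setminus\{0\}$, and the
hermitian metric $\sum\|z\|^{-2i}|dz_i|^2$ is $\C^*$-invariant. Let $\nu$ be
the smooth vector field of type $(1,0)$ which is orthogonal to $\ker df$ and
satisfies $df(\nu)=1$. Let $\phi(s,t)$ be the image of $s$ under the
time-one flow of $t\nu+\bar t\bar\nu$. This map is equivariant and satisfies
the two equations. Along $\{t=0\}$ its differential is a complex linear
isomorphism.

The induced map between the quotients by $\C^*$ is the identity on the
compact curve $E$ and a local diffeomorphism along $E$. Hence it is a
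diffeomorphism near $E$. Over this neighbourhood $\phi$ is a map of
principal bundles, so it is a diffeomorphism as well.
\end{proof}

The set $\{\eta\le\epsilon\}\subset S^\times\times\C$ is compact modulo
$\C^*$. Therefore
\begin{equation}\label{eq-norm}
\|\phi\|\asymp1/\rho\quad\text{on }\{\eta\le\epsilon\},
\end{equation}
where $\asymp$ means that the ratio is bounded above and below by positive
constants.

Let $W'=\{\eta<2\epsilon\}\subset W$. We denote by $J_0$ the complex
structure of $W$, and by $J$ the complex structure on $W'\setminus A^\circ$
obtained by pulling back that of $\C^3$ with $\phi$.

\begin{proposition}\label{prop-flat}
The tensor $\Phi=J-J_0$, extended by zero, is smooth on $W'$ and vanishes to
infinite order along $A^\circ$.
\end{proposition}

\begin{proof}
We use the local coordinates $\xi=\log x$, $\zeta=\log w$ and $t$. We write
$\Phi$ as a matrix with respect to $\partial_\xi$, $\partial_\zeta$,
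$\partial_t$ and their conjugates. Let $D^j\Phi$ stand for any partial
derivative of order $j$ of any entry. We claim that
\begin{equation}\label{eq-est}
|D^j\Phi|\le c_j\,(1+|\ell|)^{j+2}\,(1+|t|)\,\rho^6
\quad\text{on }\{\rho\le1,\ \eta\le\epsilon\}.
\end{equation}

The function $t$ is holomorphic for both structures, so
$dt\circ\Phi=d\bar t\circ\Phi=0$. The tensor $\Phi$ is $\C^*$-invariant and
vanishes along $\{t=0\}$. The vector fields $\partial_\xi$,
$\partial_\zeta$, $w^{-6}\partial_t$ and the forms $d\xi$, $d\zeta$ are
$\C^*$-invariant. Consequently each entry has one of the forms
\[
\Psi(\xi,w^6t),\qquad w^6\,\Psi(\xi,w^6t),\qquad\bar w^6\,\Psi(\xi,w^6t),
\]
where $\Psi$ is smooth, periodic in $\operatorname{Im}\xi$, and
$\Psi(\xi,0)=0$.

Assume first that $0\le\ell\le h$. Then $|w|\asymp\rho$, and the arguments
of $\Psi$ stay in a set which is compact modulo the period. Derivatives with
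respect to $\xi$, $\zeta$ and their conjugates preserve the three forms
above. A derivative with respect to $t$ or $\bar t$ produces a factor $w^6$
or $\bar w^6$. Hence every $D^j\Phi$ is $O(|w^6t|+|w|^6)$, which proves
\eqref{eq-est} in this range.

An arbitrary point is moved into this range by some $\gamma^m$ with
$|m|\le1+|\ell|/h$. In our coordinates $\gamma^m$ is affine, with linear
part
\[
(\xi,\zeta,t)\mapsto(\xi,\zeta-m\xi,t).
\]
This linear map and its inverse have norm $O(1+|m|)$. Since $\Phi$, $\rho$
and $t$ are $\gamma$-invariant, \eqref{eq-est} follows.

Now consider a small neighbourhood of a point of $A^\circ$ in a chart
$U_k\times\C$, with coordinates $(a,b,\tau)$. There $\rho\le1$ and
$\eta\le\epsilon$. The functions $\xi$ and $\zeta$ are linear combinations
of $\log a$ and $\log b$, and $t=\tau/(ab)$. Both $1/|a|$ and $1/|b|$ are
$O(1/|x|)$. So each derivative of $(\xi,\zeta,t)$ with respect to
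$(a,b,\tau)$ is bounded by a power of $1/|x|$. The inverse Jacobian matrix
has entries which are polynomials in $a,b,\tau$.

By \eqref{eq-est}, each derivative of each entry of $\Phi$ in the
coordinates $(a,b,\tau)$ is therefore bounded by $\rho^6$ times a power of
$1/|x|$. By Lemma~\ref{lem-T} it is $O(|x|^N)$ for all $N$. This proves the
proposition.
\end{proof}

Thus $J$ extends to a smooth almost complex structure on $W'$. Its Nijenhuis
tensor vanishes on a dense subset, hence everywhere. By the theorem of
Newlander and Nirenberg \cite{NN}, $(W',J)$ is a complex manifold. We have
$J=J_0$ along $A^\circ$ and along $\{\tau=0\}$. Hence the local branches of
$A^\circ$ and the set $\{\tau=0\}$ are smooth complex hypersurfaces for $J$,
and they meet transversally.

We glue $(W',J)$ to $\C^3$ by means of $\phi$ and obtain
\[
X^\circ=\C^3\cup A^\circ .
\]
By \eqref{eq-norm}, a sequence in $\C^3$ which converges to a point of
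$A^\circ$ is unbounded. So $X^\circ$ is Hausdorff. The actions of $\C^*$ on
the two pieces give a smooth action on $X^\circ$, which is holomorphic by
continuity. Let
\[
S_0=\{f=0\}\cup C_0,\qquad\Omega=dz_1\wedge dz_2\wedge dz_3 .
\]

\begin{lemma}\label{lem-div}
On $X^\circ$ the function $f$ is meromorphic with divisor $S_0-A^\circ$, and
the form $\Omega$ is meromorphic with divisor $-2A^\circ$.
\end{lemma}

\begin{proof}
Near a point of $A^\circ\setminus C_0$ the function $1/f=x/\tau$ is smooth.
It is holomorphic outside $A^\circ$, hence holomorphic, and it vanishes to
first order along $A^\circ$. By Levi's theorem $f$ extends meromorphically
across the curve $C_0$.

The form $\Omega_0=d\xi\wedge d\zeta\wedge dt$ is well defined and nowhere
zero on $S^\times\times\C$. Like $\Omega$, it has weight $6$. The ratio of
the volume forms $\phi^*(\Omega\wedge\bar\Omega)$ and
$\Omega_0\wedge\bar\Omega_0$ is therefore $\C^*$-invariant. Hence it is
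bounded above and below on $\{\eta\le\epsilon\}$. In a chart $U_k\times\C$
we have
\[
\Omega_0=\pm\,x^{-2}\,da\wedge db\wedge d\tau .
\]
At a smooth point of $A^\circ$, the modulus of a $J$-holomorphic local
equation of $A^\circ$ is comparable with $|x|$. So $\Omega$ has a pole of
order exactly two there. Levi's theorem again takes care of the singular
locus of $A^\circ$.
\end{proof}

\section{The quotient surface}

We keep the following notation until the end of the article.
\begin{itemize}
\item $P=X^\circ\setminus S_0$. The function $1/f$ is holomorphic on $P$, of
weight $-6$, with reduced zero divisor $A^\circ\cap P$.
\item $\eta$ is extended by the value $2\epsilon$ outside $W'$. It becomes a
continuous invariant function on $X^\circ\setminus\{0\}$.
\item $\Sigma_1=\{z\in\C^3:\|z\|=1,\ \eta\ge\epsilon\}$.
\item $\Sigma_2$ is the image of $\Delta_1\cap\{\eta\le\epsilon\}$ in $W'$.
\item $\Sigma=\Sigma_1\cup\Sigma_2$. This is a compact subset of $P$.
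\end{itemize}

\begin{proposition}\label{prop-Y}
The action of $\C^*$ on $P$ is proper, and $\Sigma$ meets every orbit. The
quotient $Y=P/\C^*$ is a compact normal surface with the following
properties.
\begin{enumerate}
\item $Y$ has three singular points, of types $A_1$, $A_2$ and $A_5$. The
corresponding isotropy groups are $\mu_2$, $\mu_3$ and $\mu_6$. Over
$Y_\reg$ the action is free.
\item The image $C$ of $A^\circ\cap P$ is an irreducible curve,
$Y\setminus C=H\setminus E$, and $K_Y\sim-C$.
\item The topological Euler characteristic of $Y$ is $4$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $\langle\gamma\rangle\times\C^*$ acts on $T\times\C^*$ and
permutes the level sets of $\tau$ transitively. The stabilizer of
$\{\tau=1\}\simeq T$ is generated by $\mu_6$ and by
\[
(x,w)\mapsto(qx,\,q^{1/6}x^{-1}w).
\]
By Lemma~\ref{lem-T} it acts properly on $T$. Hence $\C^*$ acts properly on
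$P\cap\{\eta<2\epsilon\}$. It also acts properly on
$P\cap\{\eta>0\}=\C^3\setminus\{f=0\}$.

Suppose that $p_j\to p$ and $\lambda_j\cdot p_j\to p'$ in $P$. Then
$\eta(p)=\eta(p')$, so both limits lie in one of these two invariant open
sets. Thus $(\lambda_j)$ has a convergent subsequence, and the action on $P$
is proper.

By the slice theorem \cite{Ho}, $Y$ is a normal complex space. Locally over
$Y$ the manifold $P$ has the form $(\mathbb B\times\C^*)/\mu_k$, where
$\mathbb B\subset\C^2$ is a ball on which the isotropy group $\mu_k$ acts
linearly. By Lemma~\ref{lem-cover}(2) the image of $\Sigma$ contains the
dense set $Y\setminus C$. This image is compact, so it is all of $Y$.

(1) On $\C^3\setminus\{f=0\}$ the non-free orbits are the punctured
$z_2$-axis and $z_3$-axis. On $A^\circ\cap P$ the action is free outside the
double curve $\{a_0=b_0=0\}$, because $\C^*$ preserves the components of the
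chain while $\gamma$ shifts them. The double curve is one orbit. Its
isotropy group $\mu_6$ acts on the normal space with weights $(-1,1)$, which
gives a singularity of type $A_5$.

(2) The curve $C$ is the quotient of the chain by the stabilizer described
above. It is irreducible, and homeomorphic to a sphere with two points
identified. Let $e$ be the vector field generating the action. The $2$-form
$\iota_e\Omega/f$ is invariant and horizontal, so it descends to $Y_\reg$.
By Lemma~\ref{lem-div} its divisor is $-C$.

(3) We have $\chi(Y)=\chi(H)-\chi(E)+\chi(C)=3-0+1$.
\end{proof}

\begin{lemma}\label{lem-rational}
The surface $Y$ is projective and rational, and has Picard number two.
\end{lemma}

\begin{proof}
Let $\tilde Y\to Y$ be the minimal resolution. It is crepant, so
$-K_{\tilde Y}$ is effective and non-zero. Hence all plurigenera of
$\tilde Y$ vanish.

The surface $H_\reg$ is the quotient by $\C^*$ of the complement of two axes
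in $\C^3$, so it is simply connected. Therefore
$H_1(H_\reg\setminus E,\Z)$ is generated by a meridian of $E$. This meridian
has finite order because $E^2=6$. Since $H_\reg\setminus E$ is Zariski open
in $\tilde Y$, we get $b_1(\tilde Y)=0$.

By the Enriques--Kodaira classification \cite{BHPV}, a compact surface with
Kodaira dimension $-\infty$ and $b_1=0$ is rational. The surface $Y$ is
obtained from $\tilde Y$ by contracting to rational double points, so it is
projective and $\Q$-factorial \cite{Ar}. There are $1+2+5=8$ exceptional
curves. Thus $\chi(\tilde Y)=12$ and $b_2(\tilde Y)=10$, and the Picard
number of $Y$ is $10-8=2$.
\end{proof}

The fact that $1/f$ has weight $-6$ and only a simple zero imposes strong
divisibility conditions.

\begin{lemma}\label{lem-divisible}
Let $R\subset Y$ be an irreducible curve which avoids the $A_5$ point. If
$R$ also avoids the $A_2$ point, then $C\cdot R$ is divisible by $3$. If $R$
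also avoids the $A_1$ point, then $C\cdot R$ is divisible by $2$.
\end{lemma}

\begin{proof}
Outside the $A_5$ and $A_2$ points all isotropy groups are contained in
$\mu_2$. There the holomorphic functions of weight $-2$ on $P$ form an
invertible sheaf on $Y$. Its third power has the section $1/f$, with divisor
$C$. This proves the first statement. For the second, use the functions of
weight $-3$.
\end{proof}

Let $y_1,y_2$ be coordinates centered at a smooth point of a surface, on a
bidisc $B$. The \emph{$(1,6)$-blow-up} of this point replaces $B$ by
\begin{equation}\label{eq-blowup}
\big\{(r,v_1,v_2)\in\C^3:(rv_1,r^6v_2)\in B,\ (v_1,v_2)\ne0\big\}/\C^*,
\end{equation}
where $\C^*$ acts with weights $(1,-1,-6)$. Its exceptional curve is
$\{r=0\}$. The functions $y_1=rv_1$ and $y_2=r^6v_2$ vanish on it to orders
$1$ and $6$, and its discrepancy is $1+6-1=6$.

\begin{proposition}\label{prop-blowup}
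There is a morphism $\pi:Y\to Z\simeq\P(1,2,3)$ which is the
$(1,6)$-blow-up of a smooth point $o\in Z$, for suitable local coordinates.
The curve $C$ is not contracted by $\pi$.
\end{proposition}

\begin{proof}
The divisor $K_Y\sim-C$ is not nef. By the cone and contraction theorems
\cite[Theorem 3.7]{KM}, a $K_Y$-negative extremal ray can be contracted. As
the Picard number is two, the contraction is either a $\P^1$-fibration or
birational. A general fiber of a $\P^1$-fibration would avoid the singular
points and have intersection number $2$ with $C$. This contradicts
Lemma~\ref{lem-divisible}.

We therefore get a birational morphism $\pi:Y\to Z$ onto a projective
surface of Picard number one. It contracts an irreducible curve $R$ with
$R^2<0$ and $K_Y\cdot R<0$. The strict transform $\tilde R\subset\tilde Y$
satisfies the same two inequalities, so it is a $(-1)$-curve. Hence
$C\cdot R=1$, and in particular $C\ne R$.

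Consider a singular point of type $A_n$. Let $D_1,\ldots,D_n$ be the chain
of curves above it, and put $d_i=\tilde R\cdot D_i\ge0$. The contribution of
this point to $R^2-\tilde R^2$ is
\[
\sum_{i,j}d_id_j\,\frac{\min(i,j)\,(n+1-\max(i,j))}{n+1}.
\]
It is at least $n/(n+1)$ if $R$ passes through the point. The sum of all
contributions is $R^2+1<1$. So $R$ passes through at most one singular
point. Since $C\cdot R=1$, Lemma~\ref{lem-divisible} shows that $R$ passes
through the $A_5$ point. For $n=5$ the contribution is smaller than $1$ only
if $(d_i)=(1,0,0,0,0)$ or $(0,0,0,0,1)$.

The curves of $\tilde Y$ above $o=\pi(R)$ thus form a chain with
self-intersection numbers
\[
-1,\,-2,\,-2,\,-2,\,-2,\,-2 .
\]
They can be blown down one after the other, so $o$ is a smooth point. In
reverse order we have six blow-ups. After the first, each center lies on the
latest exceptional curve and on no other. Hence there is a smooth curve germ
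$\{y_2=0\}$ whose strict transforms pass through all the centers. In
coordinates $(y_1,y_2)$ the six blow-ups are toric, and $\tilde R$
corresponds to the ray $(1,6)$. Therefore $\pi$ is the $(1,6)$-blow-up.

It remains to identify $Z$. Its singularities are of types $A_1$ and $A_2$.
The divisor $-K_Z\sim\pi(C)$ is effective and non-zero, hence ample. The
minimal resolution of $Z$ has Picard number $4$, so $Z$ is a del Pezzo
surface of degree $6$ with singularities $A_1+A_2$. There is only one such
surface up to isomorphism: its minimal resolution is $\P^2$ blown up in
three infinitely near collinear points \cite[\S8.4]{Do}. Since $\P(1,2,3)$
is such a surface, $Z\simeq\P(1,2,3)$.
\end{proof}

\section{Closing the end}

Let $V$ be a second copy of $\C^3$, with the action
\[
\lambda\cdot u=(\lambda^{-1}u_1,\lambda^{-2}u_2,\lambda^{-3}u_3),
\]
and identify $Z$ with $(V\setminus\{0\})/\C^*$. Let $B$ be a small bidisc
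around $o$ in the coordinates of Proposition~\ref{prop-blowup}. Choose a
holomorphic section $\sigma:B\to V\setminus\{0\}$. Put
\[
O=\{(r,v_1,v_2)\in\C^3:(rv_1,r^6v_2)\in B\},
\]
with $\C^*$ acting with weights $(1,-1,-6)$. We glue $O$ to $V$ by the
equivariant open embedding
\[
O\cap\{r\ne0\}\to V,\qquad
(r,v_1,v_2)\mapsto r\cdot\sigma(rv_1,r^6v_2).
\]
A sequence which converges to a point of $\{r=0\}$ is unbounded in $V$. So
the result is a Hausdorff complex manifold
\[
X^\infty=V\cup O .
\]
Let $K\subset X^\infty$ be the union of $0\in V$ and the axis
$\{v_1=v_2=0\}\subset O$. This is a compact rational curve. By
\eqref{eq-blowup}, the quotient of $P'=X^\infty\setminus K$ by $\C^*$ is
$Y$. Over $Y_\reg$ the manifold $P'$ is a principal bundle.

\begin{lemma}\label{lem-kappa}
There is a continuous proper function $\kappa:X^\infty\to[0,\infty)$ with
zero set $K$ and $\kappa(\lambda\cdot p)=\kappa(p)/|\lambda|$.
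\end{lemma}

\begin{proof}
Choose a continuous function $\psi\ge0$ on $Z$ which vanishes only at $o$
and equals $\max(|y_1|,|y_2|^{1/6})/\|\sigma(y)\|$ near $o$. Put
$\kappa(u)=\|u\|\,\psi([u])$ on $V\setminus\{0\}$ and $\kappa(0)=0$. Near
$\{r=0\}$ this function equals $\max(|v_1|,|v_2|^{1/6})$. So it extends
continuously to $X^\infty$, and its zero set is $K$.

Consider a sequence on which $\kappa$ is bounded. If it has a subsequence
which is bounded in $V$ or contained in $\{r=0\}$, then it has an
accumulation point. Otherwise $\|u\|\to\infty$ and $\psi([u])\to0$. Then
$r\to0$ while $v_1,v_2$ are bounded, so there is an accumulation point in
$O$.
\end{proof}

\begin{proposition}\label{prop-glue}
There is a $\C^*$-equivariant biholomorphic map $P\simeq P'$. Under this map
$1/f$ extends to a holomorphic function on $X^\infty$ which vanishes on $K$.
\end{proposition}

\begin{proof}
The curve $\pi(C)$ belongs to $|-K_Z|=|\O_Z(6)|$. It is therefore defined by
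a polynomial $g$ on $V$ of weight $-6$. From $K_Y=\pi^*K_Z+6R$ and
$K_Y\sim-C$ we obtain
\[
\pi^*\pi(C)=C+6R .
\]
On $O\cap\{r\neq0\}$ we have $g=r^{-6}\,g(\sigma(rv_1,r^6v_2))$. So $g$
extends holomorphically to $X^\infty$ and does not vanish identically on
$\{r=0\}$. Its divisor on $P'$ is the preimage of $C$. Also $g$ vanishes on
$K$, because $o\in\pi(C)$.

Over a small open subset of $Y_\reg$ choose sections of the principal
bundles $P$ and $P'$. They turn $1/f$ and $g$ into two local equations of
$C$, whose ratio is a unit. The sixth roots of this unit correspond to the
local isomorphisms $P\to P'$ which pull $g$ back to $1/f$. Thus these local
isomorphisms form an unramified covering of $Y_\reg$ of degree six.

The manifold $Y_\reg$ contains $Z_\reg\setminus\{o\}$ as a Zariski open
subset, so it is simply connected. Hence the covering has a section, and we
get an isomorphism $P\simeq P'$ over $Y_\reg$.

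Over a suitable neighbourhood of a singular point of $Y$, both $P$ and $P'$
are Stein manifolds. The orbit above the singular point has codimension two.
By Hartogs' theorem the isomorphism and its inverse extend across these
orbits.
\end{proof}

We now glue $X^\circ$ and $X^\infty$ along $P\simeq P'$ and define
\[
X=X_q=X^\circ\cup X^\infty,\qquad A=A^\circ\cup K .
\]
Note that $X\setminus X^\circ=K$ and $X\setminus X^\infty=S_0$.

\begin{proposition}\label{prop-compact}
The space $X$ is Hausdorff and compact.
\end{proposition}

\begin{proof}
Let $\Lambda_i=\{\lambda\cdot p:|\lambda|\ge1,\ p\in\Sigma_i\}$ and
$\Lambda=\Lambda_1\cup\Lambda_2$. Let $c>0$ and $c'$ be the minimum and the
maximum of $\kappa$ on $\Sigma$. Since $\Sigma$ meets every orbit in $P$, we
have
\begin{equation}\label{eq-Lambda}
\{0<\kappa<c\}\subset\Lambda\subset\{\kappa\le c'\}.
\end{equation}

To see that $X$ is Hausdorff, it suffices to separate $S_0$ from $K$. The
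set
\[
\Lambda_1=\{z\in\C^3:\|z\|\ge1,\ \eta\ge\epsilon\}
\]
is closed in $X^\circ$ and disjoint from $S_0$. On $\Lambda_2$ the function
$\rho$ is bounded, so by \eqref{eq-norm} the origin of $\C^3$ is not in its
closure. The other points of $S_0$ lie in $W'\cap\{\tau=0\}$, and they are
not in the closure of $\Lambda_2$ by Lemma~\ref{lem-cover}(3). Hence $S_0$
has a neighbourhood in $X^\circ$ which is disjoint from $\Lambda$. By
\eqref{eq-Lambda} it is disjoint from the neighbourhood $\{\kappa<c\}$ of
$K$.

For compactness, let $z\in\C^3\setminus\{0\}$. There are three cases.
\begin{itemize}
\item If $\eta\ge\epsilon$, then $\|z\|\le1$ or $z\in\Lambda_1$.
\item If $\eta\le\epsilon$ and $\rho\ge1$, then $z$ lies in a fixed closed
ball, by \eqref{eq-norm}.
\item If $\eta\le\epsilon$ and $\rho\le1$, then by
Lemma~\ref{lem-cover}(1) the point $z$ lies in $\Lambda_2$ or in the image
of the compact set $\Delta\cap\{\eta\le\epsilon\}$.
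\end{itemize}
By \eqref{eq-Lambda} and Lemma~\ref{lem-kappa}, $\Lambda$ is contained in a
compact subset of $X^\infty$. So the dense subset $\C^3$ of the Hausdorff
space $X$ is contained in a compact set. Therefore $X$ is compact.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Proposition~\ref{prop-compact}, $X$ is a compact complex manifold, and by
construction $X\setminus A=\C^3$.

\emph{Statements (1) and (2).} We have $A\cap X^\circ=A^\circ$ and
$A\cap X^\infty=\{g=0\}$. So $A$ is a hypersurface. It is irreducible,
because $A^\circ$ is irreducible and $K$ is a curve.

The complement of $A$ is contractible. Hence $X$ is simply connected, and
\[
H^2(X,\Z)\simeq H^2(X,X\setminus A;\Z)\simeq H_4(A,\Z)=\Z[A].
\]
Since $K$ has codimension two, Lemma~\ref{lem-div} shows that $K_X=-2A$ and
that $f$ is meromorphic on $X$ with divisor $S_0-A$.

All gluing maps were equivariant, so $\C^*$ acts on $X$. There are no fixed
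points in $P$. The fixed points in $S_0$ are $0\in\C^3$ and the node of
$C_0$. At the node, the coordinates $(a_0,b_0,\tau)$ have weights
$(-1,1,6)$, and $J=J_0$. The fixed points in $K$ are the origins of $O$ and
of $V$. This gives the stated weights.

It follows that $\chi(X)=4$, and hence $b_3(X)=0$. By Bott's residue formula
\cite{Bo}, $c_1^3$ is the sum over the fixed points of the cube of the sum
of the weights divided by their product. Thus
\[
8A^3=c_1^3=36-36-36+36=0 .
\]

\emph{Statement (3).} The surface $S_0$ is closed in $X$ and smooth outside
$0\in\C^3$. Replacing this point by the zero section of $L^{-1}$, we obtain
a smooth compact surface $\tilde S_0$. (It is a parabolic Inoue surface.)

The complement $\tilde S_0\setminus C_0$ is the total space of $L^{-1}$, so
its first homology group is $H_1(E,\Z)\simeq\Z^2$. The group
$H_1(\tilde S_0,\Z)$ is the quotient of this group by the class of a
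meridian of the irreducible curve $C_0$. A meridian is given by $w=1$,
$|x|=\delta$, with $\delta$ small. It projects to a primitive class on
$E=\C^*/q^\Z$. Hence $b_1(\tilde S_0)=1$.

Suppose that $X$ were bimeromorphic to a K\"ahler manifold. Then $X$ would
belong to Fujiki's class $\mathcal C$. This class is stable under passing to
subvarieties and under modifications, and its smooth members have even first
Betti number \cite{Fj}. This contradicts $b_1(\tilde S_0)=1$. In particular
$X$ is not Moishezon.

\emph{Statement (4).} Because of $f$ and (3), the algebraic dimension of $X$
is $1$ or $2$. Suppose that it is $2$. Then there are a modification
$X'\to X$ and a holomorphic map $\varphi:X'\to M$ with connected fibers onto
a projective surface, such that all meromorphic functions on $X'$ come from
$M$ \cite[\S3]{Ue}.

The image in $X$ of a general fiber $F$ is a compact curve. It is not
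contained in $A$, and it meets $A$ because $\C^3$ contains no compact curve.
So the pull-back $A'$ of $A$ has positive degree on $F$, and $kA'$ is very
ample on $F$ for large $k$. The sheaf $\varphi_*\O(kA')$ is coherent, so it
is globally generated after twisting with a sufficiently ample line bundle.
Quotients of its sections then give a meromorphic function on $X'$ which is
not constant on $F$. This is a contradiction.

So every meromorphic function on $X$ is algebraic over $\C(f)$. The surfaces
$\{f=t\}$ are irreducible. Hence such a function is constant on the general
one, and is a rational function of $f$.

\emph{Statement (5).} By (4), the pencil spanned by $S_0$ and $A$ is
determined by the complex manifold $X$. Its base locus is $C_0$. Near a
point of $C_0$ write $f=s_0/s_1$, where $s_0$ and $s_1$ are local equations
of $S_0$ and $A$. At this point $ds_0\ne0$, and $ds_1$ is either zero or
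independent of $ds_0$. Therefore the members $\{s_0=ts_1\}$ with $t\in\C^*$
are smooth along $C_0$, and they are smooth in $\C^3$ as well.

The member $A$ is singular along a curve. So $S_0$ is the only member with
exactly one singular point. The exceptional curve of the minimal resolution
of this point is $E_q$. Thus $X$ determines $E_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take any of the manifolds $X_q$ and apply statements (1) and (3) of
Theorem~\ref{thm2}.
\end{proof}

\begin{thebibliography}{BHPV}

\bibitem[Ah]{Ah} K.~Ahara, \emph{$6$-dimensional almost complex
$S^1$-manifolds with $\chi(M)=4$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math.
38 (1991).

\bibitem[Ar]{Ar} M.~Artin, \emph{Some numerical criteria for contractability
of curves on algebraic surfaces}, Amer. J. Math. 84 (1962).

\bibitem[BHPV]{BHPV} W.~Barth, K.~Hulek, C.~Peters, A.~Van de Ven,
\emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

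\bibitem[Bo]{Bo} R.~Bott, \emph{Vector fields and characteristic numbers},
Michigan Math. J. 14 (1967).

\bibitem[BM]{BM} L.~Brenton, J.~Morrow, \emph{Compactifications of $\C^n$},
Trans. Amer. Math. Soc. 246 (1978).

\bibitem[Do]{Do} I.~Dolgachev, \emph{Classical algebraic geometry},
Cambridge Univ. Press, 2012.

\bibitem[En]{En} I.~Enoki, \emph{Surfaces of class $\mathrm{VII}_0$ with
curves}, T\^ohoku Math. J. 33 (1981).

\bibitem[Fj]{Fj} A.~Fujiki, \emph{On automorphism groups of compact K\"ahler
manifolds}, Invent. Math. 44 (1978); \emph{Closedness of the Douady spaces
of compact K\"ahler spaces}, Publ. RIMS 14 (1978).

\bibitem[Fu1]{Fu1} M.~Furushima, \emph{The complete classification of
compactifications of $\C^3$ which are projective manifolds with the second
Betti number one}, Math. Ann. 297 (1993).

\bibitem[Fu2]{Fu2} M.~Furushima, \emph{Non-projective compactifications of
$\C^3$ (I)}, Kyushu J. Math. 50 (1996).

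\bibitem[HHN]{HHN} M.~Haskins, H.-J.~Hein, J.~Nordstr\"om,
\emph{Asymptotically cylindrical Calabi--Yau manifolds}, J. Differential
Geom. 101 (2015).

\bibitem[Hi]{Hi} F.~Hirzebruch, \emph{Some problems on differentiable and
complex manifolds}, Ann. of Math. 60 (1954).

\bibitem[Ho]{Ho} H.~Holmann, \emph{Komplexe R\"aume mit komplexen
Transformationsgruppen}, Math. Ann. 150 (1963).

\bibitem[HV]{HV} J.-M.~Hwang, D.~Varolin, \emph{A compactification of
$(\C^*)^4$ with no non-constant meromorphic functions}, Ann. Inst. Fourier
52 (2002).

\bibitem[In]{In} M.~Inoue, \emph{New surfaces with no meromorphic
functions}, Proc. Internat. Congress of Mathematicians (Vancouver, 1974),
Vol.~1.

\bibitem[Ja]{Ja} D.~Jang, \emph{Circle actions on almost complex manifolds
with $4$ fixed points}, Math. Z. 294 (2020).

\bibitem[JR]{JR} N.~Joshi, P.~Roffelsen, \emph{On the monodromy manifold of
$q$-Painlev\'e VI and its Riemann--Hilbert problem}, Comm. Math. Phys. 404
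(2023).

\bibitem[Ko]{Ko} K.~Kodaira, \emph{Holomorphic mappings of polydiscs into
compact complex manifolds}, J. Differential Geom. 6 (1971/72).

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[KP]{KP} A.~Kuznetsov, Yu.~Prokhorov, \emph{Prime Fano threefolds of
genus $12$ with a $\mathbb G_m$-action}, \'Epijournal G\'eom. Alg\'ebrique 2
(2018).

\bibitem[LM]{LM} F.~Lescure, L.~Meersseman, \emph{Compactifications
\'equivariantes non k\"ahl\'eriennes d'un groupe alg\'ebrique
multiplicatif}, Ann. Inst. Fourier 52 (2002).

\bibitem[Li]{Li} C.~Li, \emph{On sharp rates and analytic compactifications
of asymptotically conical K\"ahler metrics}, Duke Math. J. 169 (2020).

\bibitem[LZ]{LZ} C.~Li, Z.~Zhou, \emph{K\"ahler compactification of $\C^n$
and Reeb dynamics}, arXiv:2409.10275.

\bibitem[Lo]{Lo} E.~Looijenga, \emph{Rational surfaces with an
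anti-canonical cycle}, Ann. of Math. 114 (1981).

\bibitem[MU]{MU} S.~Mukai, H.~Umemura, \emph{Minimal rational threefolds},
Lecture Notes in Math. 1016, Springer, 1983.

\bibitem[NN]{NN} A.~Newlander, L.~Nirenberg, \emph{Complex analytic
coordinates in almost complex manifolds}, Ann. of Math. 65 (1957).

\bibitem[Od]{Od} T.~Oda, \emph{Lectures on torus embeddings and
applications}, Tata Institute of Fundamental Research, 1978.

\bibitem[PS1]{PS1} T.~Peternell, M.~Schneider, \emph{Compactifications of
$\C^3$. I}, Math. Ann. 280 (1988).

\bibitem[PS2]{PS2} T.~Peternell, M.~Schneider, \emph{Compactifications of
$\C^n$: a survey}, Proc. Sympos. Pure Math. 52, Part 2, Amer. Math. Soc.,
1991.

\bibitem[RV]{RV} R.~Remmert, A.~Van de Ven, \emph{Zwei S\"atze \"uber die
komplex-projektive Ebene}, Nieuw Arch. Wisk. (3) 8 (1960).

\bibitem[Ue]{Ue} K.~Ueno, \emph{Classification theory of algebraic varieties
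and compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.

\bibitem[W1]{W1} J.~Winkelmann, \emph{On manifolds with trivial logarithmic
tangent bundle}, Osaka J. Math. 41 (2004).

\bibitem[W2]{W2} J.~Winkelmann, \emph{On manifolds with trivial logarithmic
tangent bundle: The non-K\"ahler case}, arXiv:math/0511462.

\bibitem[Wl]{Wl} J.~W{\l}odarczyk, \emph{Birational cobordisms and
factorization of birational maps}, J. Algebraic Geom. 9 (2000).

\end{thebibliography}
\end{document}
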